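\documentclass[reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Av}{\mathbb E}
\newcommand{\F}{\mathscr F}
\newcommand{\G}{\mathscr G}
\newcommand{\U}{\mathscr U}
\newcommand{\W}{\mathscr W}
\newcommand{\Load}{\mathscr L}
\newcommand{\Fmc}{\mathscr F_{\mathrm{mc}}}
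\newcommand{\fh}{f^{\mathrm{hom}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm d}
\newcommand{\weak}{\rightharpoonup}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[High-contrast composites with fibres and sheets]{Homogenization of nonconvex high-contrast composites with fibres and sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{homogenization, high contrast, $\Gamma$-convergence, multi-cell formula, Gowers norms, nilsequences}
\subjclass[2020]{49J45; 35B27; 74Q05; 11B30}

\begin{document}

\begin{abstract}
We study nonconvex vectorial energies of periodic composites at the double-porosity contrast, allowing the stiff phase to contain fibres and sheets. The number of stiff components that cross the body then diverges, and their states can form patterns that are correlated over macroscopic distances. We prove that the $\Gamma$-limit exists for a class of geometries that contains every planar one and, in three dimensions, laminates with any number of fibre directions. If the components extend along coordinate subspaces of a common basis, the limit is given by a multi-cell two-scale formula. With four coplanar fibre directions that formula is false: oscillations with a quadratic phase can beat every locally periodic microstructure. For the same geometry on a torus, the minimal energies need not converge at all. The existence proof uses the inverse theorem for the Gowers norms, equidistribution on nilmanifolds, and the Tarski--Seidenberg theorem.
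\end{abstract}

\maketitle
{\parskip=0pt\tableofcontents}

\section{Introduction}

Many metamaterials owe their properties to two features: the moduli of the constituents differ by orders of magnitude, and the stiff constituent is shaped into long thin pieces, such as fibres or sheets. For linear and for convex models the effective laws of such media have been studied extensively, and they are typically nonlocal. Finite elasticity and phase transitions, however, lead to nonconvex energies. In this paper we ask whether such a composite has an effective energy when convexity is dropped, and whether periodic cell problems describe it.

Let $E\subset\R^d$ be a periodic open set, the `stiff' phase, and let $D\coloneqq\R^d\setminus\bar E$ be the `soft' phase. For a body $\Omega$ and a period $\eps>0$ we consider
\begin{equation}\label{eq:energy}
\F_\eps(w)\coloneqq\int_{\Omega\cap\eps E}f_1\Big(\frac x\eps,\nabla w\Big)\de x+\int_{\Omega\cap\eps D}f_0\Big(\frac x\eps,\eps\nabla w\Big)\de x+\int_\Omega g\Big(\frac x\eps,w\Big)\de x .
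\end{equation}
The map $w$ is vector valued, no density is assumed to be convex, and $g=0$ is allowed. {\sc E. Davoli, M. Kru\v z\'ik \& V. Pagliari} \cite{DKP} studied energies with this scaling under differential constraints, in the case where $D$ is an array of isolated inclusions in a connected matrix. Their analysis rests on a decoupling of the two phases. We fix the constraint that is relevant to elasticity, namely that the field is a gradient, and we let the geometry vary.

When $E$ contains fibres, the phases do not decouple. A state of bounded energy varies slowly along each fibre, but it may change by order one from a fibre to the next, and nonconvexity can make this convenient. The soft phase makes crossing fibres interact, and the fibres carry the outcome across the body. A pattern chosen in one region thus constrains the patterns in distant regions. The usual proofs of homogenization copy an almost optimal state from a small cube to many cubes and glue the copies. Here the gluing has a cost which does not vanish, and it is not clear how the energies at two different values of $\eps$ should be compared.

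Our positive results, Theorems \ref{thm:main} and \ref{thm:formula}, can be summarized as follows.

\begin{theorem*}
The functionals \eqref{eq:energy} $\Gamma$-converge for every geometry in the plane. In three dimensions they do so for laminates with any number of fibre directions, possibly reinforced by transversal fibres. In any dimension, if the stiff components extend along coordinate subspaces of a common basis, the $\Gamma$-limit exists and is given by a multi-cell two-scale formula.
\end{theorem*}

Since the work of {\sc A. Braides} \cite{Br} and {\sc S. M\"uller} \cite{Mu} it has been known that one periodicity cell is not enough for nonconvex problems, whereas arbitrarily large finite blocks of cells are. Theorem \ref{thm:counter} shows that this principle breaks down at high contrast.

\begin{theorem*}
For straight fibres in the directions $0^\circ$, $\pm45^\circ$, $90^\circ$, the $\Gamma$-limit can be strictly smaller than the multi-cell functional. If the body is a torus and $\eps=1/M$, the minimal energies can depend on the prime divisors of $M$ and fail to converge.
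\end{theorem*}

The first phenomenon comes from the identity $(n_1+n_2)^2+(n_1-n_2)^2=2n_1^2+2n_2^2$. It lets the four families of fibres sustain a joint oscillation of the form $e^{\mathrm i\eps n^2}$, whose local frequency drifts across the body. No locally periodic state can imitate it. Quadratic phases play a similar role in the work of {\sc W. T. Gowers} \cite{Go} on arithmetic progressions, and our existence proof draws on the theory that grew out of that work. We first encode a state of bounded energy by finitely many symbols attached to the stiff components. The inverse theorem of {\sc B. Green, T. Tao \& T. Ziegler} \cite{GTZ} then shows that the interaction between the families of fibres is carried by nilsequences. Finally, the statistics of a nilsequence are fixed, up to any given error, by semialgebraic conditions on its coefficients and on $\eps$. Conditions of this kind that can be met along a sequence $\eps_k\to0$ can be met for all small $\eps$.

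We add some bibliographical remarks. The scaling in \eqref{eq:energy} is that of the double-porosity model of {\sc T. Arbogast, J. Douglas \& U. Hornung} \cite{ADH}, whose two-scale theory is due to {\sc G. Allaire} \cite{Al} and {\sc V. V. Zhikov} \cite{Zh}. Nonlocal limits for fibred media with linear or convex laws were derived by {\sc M. Bellieud \& G. Bouchitt\'e} \cite{BB98,BB02}; see also \cite{PS}. Nonconvex energies at high contrast were treated in \cite{BCP04,BCP15,CC,CCN,DKP}, and we return to these works in Subsection \ref{sec:comparison}. For nonconvex layered media in a different regime, where the stiff layers become rigid, see \cite{CK}.

\subsection{Structure of the paper}
Section \ref{sec:setting} contains the hypotheses and the precise statements, and Section \ref{sec:prelim} collects some tools. In Section \ref{sec:proof} we deduce Theorems \ref{thm:main} and \ref{thm:formula} from four intermediate propositions. Those on the stiff components are proved in Section \ref{sec:stiff}, and those on discrete patterns in Section \ref{sec:patterns}. The counterexamples are constructed in Section \ref{sec:counter}.

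\section{Setting and main results}\label{sec:setting}

\subsection{Energy functionals}
We fix $d\ge2$, $N\ge1$ and $p\in(1,\infty)$. We write $Q\coloneqq(0,1)^d$ and $[K]\coloneqq\{0,\dots,K-1\}$, and $\Av$ denotes an average or an expectation. The set $\Omega\subset\R^d$ is bounded, open, and star-shaped with respect to a ball; for instance, it is convex. The set $E$ is nonempty, open and $\Z^d$-periodic, and near each boundary point it is the subgraph of a Lipschitz function. We assume:
\begin{description}
\item[H1] $f_0,f_1\colon\R^d\times\R^{N\times d}\to\R$ and $g\colon\R^d\times\R^N\to\R$ are Carath\'eodory functions, $Q$-periodic in the first variable;
\item[H2] $\lambda|\xi|^p\le f_i(y,\xi)\le\Lambda(1+|\xi|^p)$ and $0\le g(y,u)\le\Lambda(1+|u|^p)$ for some $\lambda,\Lambda>0$;
\item[H3] $|f_i(y,\xi)-f_i(y,\xi')|\le\Lambda(1+|\xi|^{p-1}+|\xi'|^{p-1})|\xi-\xi'|$, and likewise for $g$.
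\end{description}
We call $g$ \emph{coercive} if also $g(y,u)\ge\lambda|u|^p-\Lambda$. The functional $\F_\eps$ is given by \eqref{eq:energy} on $W^{1,p}(\Omega;\R^N)$ and is $+\infty$ elsewhere in $L^p(\Omega;\R^N)$. We abbreviate
\[
h(y,u,\xi)\coloneqq\chi_D(y)f_0(y,\xi)+g(y,u).
\]

\subsection{The geometry of the stiff phase}
Every point of $\bar E$ has a neighbourhood that meets only one connected component of $E$. By periodicity, the components are therefore at mutual distances bounded from below, and they fall into finitely many classes modulo integer translations. We choose representatives $C_1,\dots,C_J$ and set
\[
L_j\coloneqq\{n\in\Z^d:C_j+n=C_j\},\qquad V_j\coloneqq\operatorname{span}L_j,\qquad E_j\coloneqq C_j+\Z^d .
\]
The quotient $\bar C_j/L_j$ is compact, so $C_j$ stays at bounded distance from $V_j$. The components $C_j+n$ are said to be of \emph{type} $j$. We speak of inclusions, fibres, sheets and networks when $\dim V_j$ equals $0$, $1$, $d-1$ and $d$, respectively.

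\begin{definition}\label{def:adm}
The set $E$ is \emph{admissible} if there is a decomposition into rational subspaces
\begin{equation}\label{eq:split}
\R^d=H\oplus\R b_1\oplus\dots\oplus\R b_{d-m},\qquad 0\le m=\dim H\le d,
\end{equation}
such that each $V_j$ is the sum of some of the lines $\R b_i$ and of a subspace which is $\{0\}$, $H$, or a hyperplane of $H$. It is \emph{Cartesian} if this holds with $H=\{0\}$.
\end{definition}

\begin{remark}[Which geometries are covered]\label{rem:geom}
No condition is imposed on the shape of the components or on the soft phase, and inclusions and networks are always allowed. If $d=2$, every $E$ is Cartesian, because periodic curves with independent directions must cross. If $d=3$, fibres in at most three independent directions give a Cartesian set. Fibres in any number of directions parallel to a plane $H$, together with sheets parallel to $H$ and fibres in one transversal direction, give an admissible set. So do sheets with any number of orientations. If $d=3$ and there are no sheets, $E$ fails to be admissible exactly when there are four fibre directions no three of which are coplanar.
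\end{remark}

\subsection{Main results}
We use sequential $\Gamma$-convergence for the weak topology of $L^p(\Omega;\R^N)$. That is, we set
\[
\F'(w)\coloneqq\inf\Big\{\liminf_{k\to\infty}\F_{\eps_k}(w_k):\eps_k\to0,\ w_k\weak w\Big\},\qquad
\F''(w)\coloneqq\inf\Big\{\limsup_{\eps\to0}\F_\eps(w_\eps):w_\eps\weak w\Big\},
\]
and we say that $\{\F_\eps\}$ $\Gamma$-converges to $\F$ if $\F'=\F''=\F$. This is a statement about the whole family, not about a subsequence.

\begin{theorem}[Existence of the effective energy]\label{thm:main}
If {\bf H1}--{\bf H3} hold and $E$ is admissible, then $\{\F_\eps\}$ $\Gamma$-converges as $\eps\to0$.
\end{theorem}

Let $\F$ denote the limit. The usual compactness argument gives the following consequence.

\begin{corollary}\label{cor:min}
Suppose also that $g$ is coercive, and let $\Load$ be a continuous affine functional on $L^p(\Omega;\R^N)$. Then $\inf(\F_\eps+\Load)\to\min(\F+\Load)$, and almost minimizers converge weakly, up to subsequences, to minimizers of $\F+\Load$.
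\end{corollary}

We now introduce the multi-cell functional. The stiff components of type $j$ contribute the density
\begin{equation}\label{eq:fhom}
\fh_j(\xi)\coloneqq\inf_{k\in\N}\inf\Big\{\fint_{kQ}\chi_{E_j}(y)f_1(y,\xi+\nabla\phi)\de y:\phi\in W^{1,p}_{\rm per}(kQ;\R^N)\Big\},
\end{equation}
which depends only on the restriction of $\xi$ to $V_j$ (Lemma \ref{lem:fhom}). Let $\W$ be the set of the maps $W\in L^p(\Omega;W^{1,p}_{\rm per}(qQ;\R^N))$, with $q\in\N$ arbitrary, that have two properties. First, $W(x,\cdot)$ equals a constant $W_C(x)$ on each component $C$ of $E$. Second, $\partial_vW_C\in L^p(\Omega;\R^N)$ whenever $C$ is of type $j$ and $v\in V_j$. For $W\in\W$ we set $\bar W(x)\coloneqq\fint_{qQ}W(x,y)\de y$, $\|W\|^p\coloneqq\int_\Omega\fint_{qQ}|W|^p$, and
\[
\G(W)\coloneqq\int_\Omega\bigg[\sum_{j=1}^J\Av_{n\in[q]^d}\,\fh_j\big(\nabla W_{C_j+n}(x)\big)+\fint_{qQ}h(y,W,\nabla_yW)\de y\bigg]\de x .
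\]
The multi-cell functional is the relaxation
\[
\Fmc(w)\coloneqq\inf\Big\{\liminf_{i\to\infty}\G(W_i):W_i\in\W,\ \sup_i\|W_i\|<\infty,\ \bar W_i\weak w\Big\}.
\]

\begin{theorem}[Multi-cell formula]\label{thm:formula}
Assume {\bf H1}--{\bf H3}. For every $E$ we have $\F''\le\Fmc$. If $E$ is Cartesian, then $\F=\Fmc$.
\end{theorem}

For the counterexamples we take $d=3$ and
\begin{equation}\label{eq:layup}
v_1=e_2,\quad v_2=e_1,\quad v_3=e_1-e_2,\quad v_4=e_1+e_2,\qquad C_j=\Big\{y:\dist\big(y,\tfrac j5e_3+\R v_j\big)<\tfrac1{20}\Big\}.
\end{equation}
The set $E=\bigcup_{j=1}^4(C_j+\Z^3)$ is admissible.

\begin{theorem}[Failure of the formula, and of homogenization on the torus]\label{thm:counter}
Let $E$ be given by \eqref{eq:layup}, $p=2$ and $N=12$. In each of the following situations there are densities satisfying {\bf H1}--{\bf H3}, with $f_0,f_1$ quadratic in $\xi$ and $g$ coercive, and a continuous affine functional $\Load$, for which the stated inequality holds.
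\begin{enumerate}
\item If $\Omega=(-1,1)^3$, then $\min(\F+\Load)<\inf(\Fmc+\Load)$. In particular, $\F\ne\Fmc$.
\item If $\Omega$ is replaced by $\R^3/\Z^3$ and $\kappa$ is a given prime, then
\[
\limsup_{M\to\infty,\ \kappa\mid M}\ \inf(\F_{1/M}+\Load)<\liminf_{M\to\infty,\ \kappa\nmid M}\ \inf(\F_{1/M}+\Load).
\]
\end{enumerate}
\end{theorem}

Since $\kappa$ is arbitrary, no fixed enlargement of the periodicity cell restores convergence on the torus for all densities.

\subsection{Comparison with other works}\label{sec:comparison}
In the papers by {\sc M. Cherdantsev \& K. D. Cherednichenko} \cite{CC}, by the same authors with {\sc S. Neukamm} \cite{CCN}, and in \cite{DKP}, the stiff phase is a single network. The closest results to ours are those of {\sc A. Braides, V. Chiad\`o Piat \& A. Piatnitski}, who allow finitely many networks and a lower order term \cite{BCP04} and, in a discrete setting, stiff inclusions as well \cite{BCP15}. In all these cases $V_j\in\{\{0\},\R^d\}$. Finitely many strongly convergent fields then describe the long-range behaviour, and the problem can be localized. To our knowledge, Theorems \ref{thm:main} and \ref{thm:formula} are the first results for general nonconvex densities at this scaling in which $0<\dim V_j<d$ is allowed.

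We also record what is not proved here. We consider gradients only, whereas \cite{DKP} deals with a class of constant rank constraints. For admissible sets that are not Cartesian we obtain the existence of $\F$, but no closed formula. In Theorem \ref{thm:counter} the nonconvexity is in $g$. Finally, we do not know whether Theorem \ref{thm:main} holds for every periodic set; the first open case is the one at the end of Remark \ref{rem:geom}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Normalizations and extensions}
Replacing $\Z^d$ by a sublattice of finite index does not change $\F_\eps$. It does not change $\W$ or $\G$ either: $E_j$ splits into some number $\nu$ of congruent families at positive distance from each other, and each family has the density $\fh_j/\nu$. Moreover, our hypotheses are stable under linear changes of variables. We choose a basis of integer vectors, adapted to \eqref{eq:split} if $E$ is admissible. We multiply it by a common multiple of the indices of $L_j$ in $V_j\cap\Z^d$, and we take the result as the standard basis. Thus we may assume that $L_j=V_j\cap\Z^d$. In the admissible case we may also assume that
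\begin{equation}\label{eq:normal}
\Z^d=\Z^m\times\Z^{d-m},\qquad L_j=L_j^\flat\times\Z^{I_j},\qquad I_j\subset\{1,\dots,d-m\},
\end{equation}
where $L_j^\flat$ is $\{0\}$, or $\Z^m$, or the kernel of a surjective linear form $\Z^m\to\Z$. The Cartesian case is $m=0$.

We choose subgroups $L_j'$ with $\Z^d=L_j\oplus L_j'$, and we let $\Pi_j$ be the projection onto $V_j$ along $\operatorname{span}L_j'$. We fix smooth $L_j$-periodic functions $\varphi_{C_j}$ with values in $[0,1]$, equal to $1$ near $\bar C_j$, and we set $\varphi_{C_j+n}\coloneqq\varphi_{C_j}(\cdot-n)$. We take them supported so close to the components that all the $\varphi_C$ have disjoint supports. For a function $\phi$, its \emph{replica} of type $j$ is
\[
\phi^\sharp\coloneqq\sum_{n\in L_j'}(\varphi_{C_j}\phi)(\cdot-n).
\]
It is $L_j'$-periodic and agrees with $\phi$ on $C_j$. The next lemma is a variant of the extension theorem in \cite{ACDP}.

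\begin{lemma}\label{lem:ext}
For each component $C$ of type $j$ there is a linear operator $\mathsf T_C$ that extends maps in $W^{1,p}_{\rm loc}(\bar C)$ to $L_j'$-periodic maps in $W^{1,p}_{\rm loc}(\R^d)$, with the following property. For every $R_0$ there are $c,R>0$ such that, for all $C$ and all $y\in C$,
\[
\|\mathsf T_Cv\|_{L^p(B(y,R_0))}\le c\|v\|_{L^p(C\cap B(y,R))},\qquad\|\nabla\mathsf T_Cv\|_{L^p(B(y,R_0))}\le c\|\nabla v\|_{L^p(C\cap B(y,R))}.
\]
\end{lemma}
\begin{proof}
By translation we may take $C=C_j$. Let $\mathsf T^0$ be an extension operator built from local reflections and an $L_j$-periodic partition of unity. Fix a ball $B\subset C_j$ and a function $\zeta\in C_c^\infty(V_j)$ whose $L_j$-translates sum to $1$. Set
\[
\bar v(y)\coloneqq\sum_{n\in L_j}\zeta(\Pi_jy-n)\fint_{B+n}v,\qquad\mathsf T_Cv\coloneqq\bar v+\big(\mathsf T^0(v-\bar v)\big)^\sharp .
\]
This is an $L_j'$-periodic extension of $v$. The function $y-\Pi_jy$ is bounded on $\supp\varphi_{C_j}$. Hence the restriction of $\mathsf T_Cv$ to $B(y,R_0)$ depends boundedly, in $L^p$ and in $W^{1,p}$, on the restriction of $v$ to $C\cap B(y,R_1)$ for some $R_1$. As $\mathsf T_C$ reproduces constants, it remains to apply the Poincar\'e inequality
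\[
\inf_{u\in\R^N}\|v-u\|_{L^p(C\cap B(y,R_1))}\le c\|\nabla v\|_{L^p(C\cap B(y,R))}.
\]
It holds for large $R$, because $C\cap B(y,R_1)$ is covered by finitely many bounded Lipschitz subdomains of $C$, and these can be joined by chains of balls in $C$. The constants are uniform in $y$ since $\bar C_j/L_j$ is compact.
\end{proof}

We write $\mathsf T^\eps_Cw(x)\coloneqq[\mathsf T_C(w(\eps\,\cdot))](x/\eps)$. Maps $w\in W^{1,p}(\Omega;\R^N)$ are first extended to $\R^d$ in any way; only their values in $\Omega$ will matter.

\subsection{Higher order Fourier analysis}
A \emph{nilmanifold} is a compact quotient $G/\Gamma$, where $G$ is a connected, simply connected nilpotent Lie group and $\Gamma$ is a lattice. It carries a fixed smooth metric. We identify $G$ with its Lie algebra through the exponential map, so that the group operations are polynomial. The word `rational' refers to the $\mathbb Q$-span of $\Gamma$. A map $\R^m\to G$ is \emph{polynomial} if it is so in these coordinates, and a family of such maps is \emph{bounded} if the degrees and the coefficients are bounded. We need two standard facts; see \cite[Appendix A]{GT12} and \cite[Appendix A]{GTreg}.
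\begin{description}
\item[N1] If $\gamma$ is a polynomial map with rational coefficients, then $n\mapsto\gamma(n)\Gamma$ is periodic on $\Z^m$. If $G'$ is a connected rational subgroup and $\gamma_0\in G$ is rational, then $G'\cap\gamma_0\Gamma\gamma_0^{-1}$ is a lattice in $G'$, commensurable with $G'\cap\Gamma$.
\item[N2] Every sequence $\Z\ni t\mapsto b^tz$, with $b\in G$ and $z\in G/\Gamma$, can be written as $P(t)\Gamma$, where $P$ belongs to a fixed bounded family of polynomial maps.
\end{description}
To see {\bf N2}, let $G=G_0=G_1\supset G_2\supset\dots$ be the lower central series. The maps $t\mapsto\prod_ib_i^{\binom ti}$ with $b_i\in G_i$ form a group, and one of them represents $b^tz$. Right multiplication by $\gamma^{\binom ti}$, with $\gamma\in\Gamma\cap G_i$, keeps $b_0,\dots,b_{i-1}$ and replaces $b_i$ by $b_i\gamma$. So the $b_i$ can be moved into fixed compact sets one after another.

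Let $\|\cdot\|_{U^{s+1}(I)}$ be the Gowers norm on a finite interval $I\subset\Z$, normalized as in \cite{GTZ}. We use it only through the next two statements.

\begin{theorem}[Inverse theorem, \cite{GTZ}]\label{thm:GTZ}
For $s\in\N$ and $\delta>0$ there are a nilmanifold $G/\Gamma$ and $c_0,c_1>0$ with the following property. If $\phi\colon I\to[-1,1]$ and $\|\phi\|_{U^{s+1}(I)}\ge\delta$, then $\Av_{t\in I}\,\phi(t)F(b^tz)\ge c_0$ for some $b\in G$, $z\in G/\Gamma$ and some $c_1$-Lipschitz function $F\colon G/\Gamma\to[-1,1]$.
\end{theorem}

\begin{lemma}[Generalized von Neumann inequality, {\cite[Proposition 7.1]{GTlin}}]\label{lem:vN}
Let $\ell_1,\dots,\ell_J\colon\Z^m\to\Z$ be affine forms whose linear parts are nonzero and pairwise nonproportional, and let $\omega\in C_c(\R^m)$. Let $s\coloneqq J+m$ and $I_\eps\coloneqq\Z\cap[-R/\eps,R/\eps]$, where $R$ is fixed and large. For every $\delta>0$ there is $\delta'>0$ such that, for small $\eps$,
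\[
\Big|\eps^m\sum_{n\in\Z^m}\omega(\eps n)\prod_j\phi_j(\ell_j(n))\Big|\le\delta\qquad\text{whenever }|\phi_j|\le1\text{ and }\min_j\|\phi_j\|_{U^{s+1}(I_\eps)}\le\delta'.
\]
\end{lemma}

The reference deals with characteristic functions of convex sets, and a continuous $\omega$ is a uniform limit of linear combinations of these.

For a real polynomial we set $\|\sum_\nu\alpha_\nu n^\nu\|_\eps\coloneqq\max_{\nu\ne0}\eps^{-|\nu|}\dist(\alpha_\nu,\Z)$. A \emph{character} of $G$ is a nonzero rational homomorphism $G\to\R$. There are countably many.

\begin{lemma}[Equidistribution, {\cite[Theorem 8.6]{GT12}}]\label{lem:equi}
Let $\eps_k\to0$, and let $P_k\colon\R^m\to G$ be polynomial maps of bounded degree such that $\|\chi\circ P_k\|_{\eps_k}\to\infty$ for every character $\chi$. Let $S\subset\R^m$ be a cube, $n_0\in\Z^m$ and $q\in\N$. Then the points $P_k(n)\Gamma$ with $n\in n_0+q\Z^m$ and $\eps_kn\in S$ become equidistributed in $G/\Gamma$ as $k\to\infty$.
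\end{lemma}
\begin{proof}
Suppose not. We apply the cited theorem, in the case of equal sides covered by its erratum, to $n\mapsto P_k(n_k+qn)$, where $n_k=O(1/\eps_k)$ is a corner of the set of indices. Along a subsequence we obtain a fixed character $\chi$ with $\chi(P_k(n_k+qn))=\sum_\nu\alpha_{k,\nu}\binom n\nu$ and $\dist(\alpha_{k,\nu},\Z)=O(\eps_k^{|\nu|})$ for $\nu\ne0$. After undoing the substitution and clearing denominators, $\|q'\chi\circ P_k\|_{\eps_k}$ is bounded for a fixed $q'\in\N$. This contradicts the assumption.
\end{proof}

We will also use the Efron--Stein inequality in this form: if a random vector is a function of $\nu$ independent variables, and changing one of them moves it by at most $\beta$, then its variance is at most $\nu\beta^2$.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:formula}}\label{sec:proof}

We state four propositions, whose proofs are given in Sections \ref{sec:stiff} and \ref{sec:patterns}. We then translate states of bounded energy into discrete patterns, and we conclude.

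\subsection{Intermediate results}
For a component $C$ of type $j$ we define a weight and a normalized energy,
\[
\mu_\eps(C)\coloneqq\eps^{d-\dim V_j},\qquad e_\eps(w,C)\coloneqq\frac1{\mu_\eps(C)}\int_{\Omega\cap\eps C}\big(|w|^p+|\nabla w|^p\big)\de x.
\]
The components for which $\eps C$ meets $\Omega$ have bounded total weight. The $K\eps$-neighbourhood of $\eps C$ meets $\Omega$ in a set of measure at most $c_K\mu_\eps(C)$.

\begin{proposition}[Lower bound on one component]\label{prop:lower}
Let $\omega\in C_c(\Omega;[0,1])$ and $R,\delta>0$. There is a finite set $\U\subset C_c^\infty(\R^d;\R^N)$, containing $0$, with the following property. If $\eps$ is small, $C$ is of type $j$ and $e_\eps(w,C)\le R$, then some $U\in\U$ satisfies
\begin{gather}
\int_{\supp\omega\,\cap\,\eps\supp\varphi_C}|\mathsf T_C^\eps w-U|^p\de x\le\delta\mu_\eps(C),\label{eq:low1}\\
\eps^d\sum_{n:\,C_j+n=C}\omega(\eps n)\fh_j(\nabla U(\eps n))\le\int_{\Omega\cap\eps C}f_1\Big(\frac x\eps,\nabla w\Big)\de x+\delta\mu_\eps(C).\label{eq:low2}
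\end{gather}
\end{proposition}

Given a weight $\omega$ and an assignment $C\mapsto U_C$ of smooth maps to the components, we write
\[
\mathsf S_\eps\coloneqq\eps^d\sum_{n\in\Z^d}\sum_{j=1}^J\omega(\eps n)\fh_j\big(\nabla U_{C_j+n}(\eps n)\big).
\]

\begin{proposition}[Correctors]\label{prop:upper}
Let $\U\subset C_c^\infty(\R^d;\R^N)$ be finite, $\omega\in C_c(\R^d;[0,1])$ and $\delta>0$. There is $c>0$ such that, for small $\eps$ and every assignment $C\mapsto U_C\in\U$, some smooth $\phi_\eps$ satisfies $|\phi_\eps|\le c\eps$, $|\nabla\phi_\eps|\le c$ and
\[
\sum_C\int_{\eps C}\omega\,f_1\Big(\frac x\eps,\nabla U_C+\nabla\phi_\eps\Big)\de x\le\mathsf S_\eps+\delta .
\]
\end{proposition}

The following objects are a discrete relative of the measures on micropatterns of {\sc G. Alberti \& S. M\"uller} \cite{AM}.

\begin{definition}
Let $(L_j)$ be a finite family of subgroups of $\Z^d$ and let $A_j$ be finite sets. A \emph{pattern} is a family $a=(a_j)$ of $L_j$-periodic maps $a_j\colon\Z^d\to A_j$, and $\tau_na\coloneqq a(\cdot+n)$. An \emph{observable} is a vector-valued function $\Phi(x,a)$ that depends on finitely many values of $a$, and is continuous and compactly supported in $x\in\R^d$. We set
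\[
\langle\Phi,a\rangle_\eps\coloneqq\eps^d\sum_{n\in\Z^d}\Phi(\eps n,\tau_na).
\]
The family $(L_j)$ is \emph{scalable} if the following holds for all $A_j$ and $\Phi$. Whenever $\langle\Phi,a^k\rangle_{\eps_k}\to\bt$ for some patterns $a^k$ and some $\eps_k\to0$, there are patterns $a^\eps$, $\eps>0$, with $\langle\Phi,a^\eps\rangle_\eps\to\bt$ as $\eps\to0$.
\end{definition}

\begin{proposition}[Sampling]\label{prop:sample}
Let $(L_j)$ have the form \eqref{eq:normal}. For every observable $\Phi$ and $\delta>0$ there are $\eta>0$ and $K\in\N$ with the following property. For small $\eps$ and every pattern $a$ there are patterns $a^z$, $z\in\Z^{d-m}$, such that each $a^z$ is $K$-periodic in the last $d-m$ variables, $a_j^z$ does not depend on $z_i$ for $i\in I_j$, and $\langle\Phi,a\rangle_\eps$ differs by at most $\delta$ from
\begin{equation}\label{eq:sample}
\eps^m\sum_{n'\in\Z^m}\int_{\R^{d-m}}\Av_{t\in[K]^{d-m}}\,\Phi\big((\eps n',x''),\tau_{(n',t)}a^{\lfloor x''/\eta\rfloor}\big)\de x''.
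\end{equation}
\end{proposition}

\begin{proposition}[Change of scale]\label{prop:scale}
Every family of the form \eqref{eq:normal} is scalable.
\end{proposition}

\subsection{Coding}
We add $L_0\coloneqq\{0\}$ to the groups $L_1,\dots,L_J$; this preserves \eqref{eq:normal}. A \emph{code} consists of a finite set $\U\subset C_c^\infty(\R^d;\R^N)$ and a finite set $\mathscr R$ of compactly supported maps in $W^{1,p}(\R^d;\R^N)$ that vanish on $E$. We take $A_0=\mathscr R$ and $A_j=\U$ for $j\ge1$. A pattern $a$ then defines an assignment $U_{C_j+n}\coloneqq a_j(n)$ and a field
\[
\mathsf D_a(x,y)\coloneqq\sum_C\varphi_C(y)U_C(x)+\sum_{n\in\Z^d}a_0(n)(y-n).
\]
Note that $\mathsf D_a(x,y)=U_C(x)$ for $y\in C$, and that $\mathsf D_{\tau_na}(x,y)=\mathsf D_a(x,y+n)$. Given $\omega\in C_c(\Omega;[0,1])$ and $\psi\in C_c(\Omega;\R^l)$, we consider the observable
\begin{equation}\label{eq:Phi}
\Phi(x,a)\coloneqq\bigg(\omega\sum_{j=1}^J\fh_j(\nabla U_{C_j})+\omega\int_Qh(y,\mathsf D_a,\nabla_y\mathsf D_a)\de y,\ \ \omega\int_Q|\mathsf D_a|^p\de y,\ \int_Q\mathsf D_a\de y\otimes\psi\bigg)
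\end{equation}
and its continuum counterpart
\[
\mathsf I_\eps(v)\coloneqq\bigg(\int\omega\,h\Big(\frac x\eps,v,\eps\nabla v\Big)\de x,\ \int\omega|v|^p\de x,\ \int v\otimes\psi\de x\bigg).
\]
Freezing the slow variable on each cell and using {\bf H3}, we get
\begin{equation}\label{eq:freeze}
\langle\Phi,a\rangle_\eps=(\mathsf S_\eps,0,0)+\mathsf I_\eps\big(\mathsf D_a(\cdot,\cdot/\eps)\big)+o(1)\qquad\text{as }\eps\to0,
\end{equation}
uniformly in $a$. This remains true if $\mathscr R$ is infinite but bounded in $W_0^{1,p}(KQ;\R^N)$ for a fixed $K$.

\begin{proposition}[Coding]\label{prop:code}
Let $\eps_k\to0$, $w_k\weak w$ and $\F_{\eps_k}(w_k)\to\mathsf E<\infty$. There is $M>0$ such that, for all $\omega$, $\psi$ and $\delta>0$, we can find a code and, along a subsequence, patterns $a^k$ for which
\[
\langle\Phi,a^k\rangle_{\eps_k}\to(t_1,t_2,t_3),\qquad t_1\le\mathsf E+\delta,\qquad t_2\le M,\qquad\Big|t_3-\int_\Omega w\otimes\psi\de x\Big|\le\delta .
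\]
\end{proposition}
\begin{proof}
Choose an open set $\Omega'\Subset\Omega$ containing the supports of $\omega$ and $\psi$, and let $\|v\|_k^p\coloneqq\int_{\Omega'}(|v|^p+|\eps_k\nabla v|^p)$. We write $\mu_k(C)$ and $e_k(C)$ for $\mu_{\eps_k}(C)$ and $e_{\eps_k}(w_k,C)$. We consider only the components for which $\eps_kC$ meets $\Omega$; the others receive the label $0$. By {\bf H2}, both $\|w_k\|_k$ and $\sum_C\mu_ke_k$ are bounded.

{\sc Step 1: the stiff labels.} We argue as in the biting lemma. Along a subsequence, $\sum_{e_k>R}\mu_ke_k$ converges for every $R\in\N$, and the limits decrease to some number as $R\to\infty$. If $R_k\to\infty$ slowly enough, then $\sum_{e_k>R_k}\mu_ke_k$ tends to the same number. Hence
\begin{equation}\label{eq:biting}
\lim_{R\to\infty}\lim_{k\to\infty}\sum_{R<e_k(C)\le R_k}\mu_k(C)e_k(C)=0.
\end{equation}
Set
\[
s_k\coloneqq\sum_{e_k(C)\le R_k}\varphi_C(\cdot/\eps_k)\,\mathsf T_C^{\eps_k}w_k,\qquad\rho_k\coloneqq w_k-s_k.
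\]
By Lemma \ref{lem:ext}, for large $k$ each summand satisfies $\|\cdot\|_k^p\le c\mu_k(C)e_k(C)$. The supports are disjoint, so $\|s_k\|_k+\|\rho_k\|_k\le c$, with $c$ independent of $\Omega'$. Moreover, $\rho_k=0$ on $\Omega\cap\eps_kC$ unless $e_k(C)>R_k$.

Let $\theta\in(0,1)$. We take $R$ large and apply Proposition \ref{prop:lower} with a small error and with a weight equal to $1$ on $\Omega'$. This gives $\U$, and a map $U_C\in\U$ for each $C$ with $e_k(C)\le R$. The other components have total weight at most $c/R$, and for them we set $U_C\coloneqq0$. Let $s_k'\coloneqq\sum_C\varphi_C(\cdot/\eps_k)U_C$. By \eqref{eq:low1}, \eqref{eq:low2} and \eqref{eq:biting} we can arrange that, for large $k$,
\begin{equation}\label{eq:step1}
\|s_k-s_k'\|_k\le\theta,\qquad\mathsf S_{\eps_k}\le\int_{\Omega\cap\eps_kE}f_1\Big(\frac x{\eps_k},\nabla w_k\Big)\de x+\theta .
\end{equation}
In the first estimate, the terms containing $\eps_k\nabla(\mathsf T_C^{\eps_k}w_k-U_C)$ are $O(\eps_k)$ by Lemma \ref{lem:ext}.

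{\sc Step 2: the soft labels.} Let $K$ be large. Take $\zeta\in C_c^\infty(KQ;[0,1])$ with $|\nabla\zeta|\le c$ and with $\zeta=1$ at distance at least $1$ from $\partial(KQ)$. We tile $\R^d$ by the cubes $\eps_k(n+KQ)$, $n\in n_k+K\Z^d$. Let $Z_k$ be the set of points of $\Omega'$ within distance $\eps_k$ of their boundaries. Averaging over $n_k\in[K]^d$, we can choose $n_k$ so that
\begin{equation}\label{eq:layer}
\int_{Z_k}\big(1+|\rho_k|^p+|\eps_k\nabla\rho_k|^p\big)\de x\le\frac cK .
\end{equation}
Call a cube \emph{good} if it lies in $\Omega'$, if it meets no $\eps_kC$ with $e_k(C)>R_k$, and if the average of $|\rho_k|^p+|\eps_k\nabla\rho_k|^p$ on it is at most $K$. The other cubes that meet $\supp\omega\cup\supp\psi$ have total measure at most $c/K+c_K/R_k$ for large $k$. We set $a_0(n)\coloneqq\zeta\,\rho_k(\eps_k(n+\cdot))$ if $\eps_k(n+KQ)$ is a good cube of the tiling, and $a_0(n)\coloneqq0$ for all other $n$. These maps vanish on $E$ and lie in a bounded set $\mathscr B\subset W_0^{1,p}(KQ;\R^N)$ that does not depend on $k$.

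Together with the $U_C$, they define $w_k'\coloneqq\mathsf D_a(\cdot,\cdot/\eps_k)$. On good cubes and outside $Z_k$ we have $w_k'-w_k=s_k'-s_k$. On $Z_k$ we have $|w_k'|+|\eps_k\nabla w_k'|\le c_\U+c(|\rho_k|+|\eps_k\nabla\rho_k|)$. On the other cubes $w_k'=s_k'$, so that $|w_k'|+|\eps_k\nabla w_k'|\le c_\U$. Recall that $h\ge0$. Then {\bf H2}, {\bf H3}, \eqref{eq:step1}, \eqref{eq:layer} and H\"older's inequality give, for large $k$,
\begin{gather*}
\int\omega\,h\Big(\frac x{\eps_k},w_k',\eps_k\nabla w_k'\Big)\de x\le\int_\Omega h\Big(\frac x{\eps_k},w_k,\eps_k\nabla w_k\Big)\de x+c\theta+\frac{c_\U}K,\\
\int\omega|w_k'|^p\de x\le c+\frac{c_\U}K,\qquad\int_{\supp\psi}|w_k'-w_k|\de x\le c\theta+cK^{1/p-1}.
\end{gather*}
Here $c$ does not depend on $\omega$, $\psi$, $\theta$ or $K$. We choose $\theta$ small and then $K$ large. By \eqref{eq:freeze} and \eqref{eq:step1} we obtain the required bounds with $\delta/2$ in place of $\delta$, except that $\mathscr B$ need not be finite.

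{\sc Step 3: finitely many soft labels.} There are finitely many ways to assign elements of $\U$ to the components $C$ for which $\supp\varphi_C$ meets $KQ$. For each of them and each $\rho\in\mathscr B$, let $v_x\coloneqq\sum_C\varphi_CU_C(x)+\rho$. The functions
\[
\bar\Omega\ni x\mapsto\int_{KQ}\big(h(y,v_x,\nabla v_x),\ |v_x|^p,\ v_x\big)\de y
\]
are bounded and Lipschitz, uniformly in $\rho$. By the Arzel\`a--Ascoli theorem, there is a finite set $\mathscr R\subset\mathscr B$, containing $0$, such that every $\rho\in\mathscr B$ can be replaced by an element of $\mathscr R$ with a change in all these functions as small as we please. We make this replacement in every good cube. The cubes are disjoint, so $\langle\Phi,a\rangle_{\eps_k}$ changes by an arbitrarily small amount. A last extraction of a subsequence concludes the proof.
\end{proof}

\subsection{$\Gamma$-convergence}
Let $x_0$ be the centre of a ball with respect to which $\Omega$ is star-shaped. For $\theta\in(1/2,1)$ let $\Theta(x)\coloneqq x_0+\theta(x-x_0)$, so that $\Theta(\bar\Omega)\subset\Omega$. By {\bf H2} and {\bf H3},
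\begin{equation}\label{eq:dilate}
f_1(y,\theta\xi)\le f_1(y,\xi)+c(1-\theta)\big(1+f_1(y,\xi)\big),
\end{equation}
and the densities $\fh_j$ inherit this inequality.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\eps_k$, $w_k$, $w$ and $\mathsf E$ be as in Proposition \ref{prop:code}. We have to show that $\F''(w)\le\mathsf E$. Fix $\psi_0\in C_c(\Omega;\R^l)$, $\theta$ and $\delta$. We apply Proposition \ref{prop:code} with $\psi\coloneqq\psi_0\circ\Theta^{-1}$ and with $\omega=1$ near $\Theta(\bar\Omega)$. By Proposition \ref{prop:scale} there are patterns $a^\eps$ with $\langle\Phi,a^\eps\rangle_\eps\to(t_1,t_2,t_3)$ as $\eps\to0$. Set
\[
v_\eps(x)\coloneqq\mathsf D_{a^\eps}(x,x/\eps)+\phi_\eps(x),
\]
with $\phi_\eps$ given by Proposition \ref{prop:upper}. The corrector changes $\mathsf I_\eps$ by $o(1)$. Hence, by \eqref{eq:freeze}, the energy of $v_\eps$ in $\{\omega=1\}$ is at most $\mathsf E+2\delta+o(1)$, while $\int\omega|v_\eps|^p\to t_2$ and $\int v_\eps\otimes\psi\to t_3$.

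Choose $z_\eps\in\Z^d$ with $\theta\eps z_\eps\to(1-\theta)x_0$, and let $w_\eps(x)\coloneqq v_{\theta\eps}(\theta x+\theta\eps z_\eps)$. This change of variables maps the microstructure of period $\eps$ onto that of period $\theta\eps$, and it maps $\Omega$ into $\{\omega=1\}$ for small $\eps$. It leaves the arguments of $h$ unchanged and multiplies the gradient in $f_1$ by $\theta$. By \eqref{eq:dilate},
\begin{gather*}
\limsup_{\eps\to0}\F_\eps(w_\eps)\le\mathsf E+2\delta+c(1-\theta)(1+\mathsf E+\delta),\qquad\limsup_{\eps\to0}\|w_\eps\|_{L^p(\Omega)}^p\le2^dM,\\
\limsup_{\eps\to0}\Big|\int_\Omega(w_\eps-w\circ\Theta)\otimes\psi_0\de x\Big|\le2^d\delta .
\end{gather*}
We let $\delta\to0$ and $\theta\to1$, and we let the components of $\psi_0$ exhaust a countable dense subset of $L^{p'}(\Omega)$. Since $M$ is fixed, a diagonal argument yields a family $w_\eps\weak w$ with $\limsup\F_\eps(w_\eps)\le\mathsf E$.
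\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
Let $W\in\W$ and write $W=\sum_C\varphi_C(y)W_C(x)+\rho(x,y)$. Only finitely many of the $W_C$ are distinct, and $\rho=0$ for $y\in E$. By dilation and mollification we approximate each $W_C$ in $L^p$, together with its derivatives along $V_j$, by maps in $C_c^\infty(\R^d;\R^N)$. We approximate $\rho$ by finite sums $\sum_i\alpha_i(x)\rho_i(y)$, where the $\alpha_i$ are smooth and the $\rho_i$ are periodic and vanish on $E$. The functional $\G$ is continuous along these approximations, so we may assume that $W$ has this special form. Let $w_\eps\coloneqq W(\cdot,\cdot/\eps)+\phi_\eps$, where $\phi_\eps$ comes from Proposition \ref{prop:upper} with a weight $\omega\ge\chi_\Omega$ close to $\chi_\Omega$ in $L^1$. By periodic averaging, $w_\eps\weak\bar W$ and $\|w_\eps\|_{L^p(\Omega)}\to\|W\|$, and $\limsup\F_\eps(w_\eps)$ exceeds $\G(W)$ by at most an arbitrarily small amount. A diagonal argument gives $\F''\le\Fmc$.

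Now let $E$ be Cartesian, and take $w_k$, $\omega$, $\psi$ and $a^k$ as in the previous proof. We apply Proposition \ref{prop:sample} with $m=0$ to $a^k$, for one large $k$, and we set
\[
W(x,y)\coloneqq\mathsf D_{a^{\lfloor x/\eta\rfloor}}(x,y).
\]
This map is $KQ$-periodic in $y$. If $C$ is of type $j$, its label does not change when $x$ moves along $V_j$. Thus $W\in\W$. The three components of \eqref{eq:sample} are the integral of $\omega$ times the integrand of $\G(W)$, the integral of $\omega\fint_{KQ}|W|^p$, and $\int\bar W\otimes\psi$. They are within $2\delta$ of $t_1$, $t_2$ and $t_3$. We pass to $W(\Theta(x),y)$, use \eqref{eq:dilate}, and diagonalize as before. This gives $\Fmc(w)\le\mathsf E$, and hence $\Fmc\le\F'$.
\end{proof}

\section{Asymptotics for the stiff components}\label{sec:stiff}

\begin{lemma}\label{lem:fhom}
The function $\fh_j$ is nonnegative and satisfies the upper bound in {\bf H2} and the estimate in {\bf H3}, with other constants. Moreover:
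\begin{enumerate}
\item $\fh_j(\xi)=\fh_j(\xi\Pi_j)$;
\item in \eqref{eq:fhom} it suffices to use smooth maps $\phi$ that are also $L_j'$-periodic;
\item if $O$ is a bounded open set with Lipschitz boundary, $\eps_k\to0$ and $u_k\weak u$ in $W^{1,p}(O;\R^N)$, then
\[
\int_O\fh_j(\nabla u)\de x\le\liminf_{k\to\infty}\int_{O\cap\eps_kE_j}f_1\Big(\frac x{\eps_k},\nabla u_k\Big)\de x.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Almost minimizers in \eqref{eq:fhom} satisfy $\fint\chi_{E_j}|\xi+\nabla\phi|^p\le c(1+|\xi|^p)$, and the first assertion follows. The replica of $y\mapsto\xi(\Pi_jy-y)$ is $Q$-periodic and has gradient $\xi\Pi_j-\xi$ on $E_j$; this proves (1). If $\phi$ is smooth and $kQ$-periodic, its energy in \eqref{eq:fhom} is the average of the energies of the replicas $(\phi(\cdot+n))^\sharp$, $n\in L_j'/kL_j'$; this proves (2). For (3), we apply the homogenization theorem of \cite{Br,Mu} to the coercive density $\chi_{E_j}f_1+\theta|\xi|^p$, whose multi-cell density is at least $\fh_j$. We then let $\theta\to0$.
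\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $U_1=0,U_2,\dots\in C_c^\infty(\R^d;\R^N)$ be dense in $C^1_{\rm loc}$. If the statement is false, there are $j$, $\eps_k\to0$, $w_k$ and $C^k=C_j+n_k$, with $e_{\eps_k}(w_k,C^k)\le R$, for which none of $U_1,\dots,U_k$ satisfies both inequalities. Since $U_1$ fails, $\eps_kC^k$ passes within $O(\eps_k)$ of $\supp\omega$. We may therefore choose $n_k$ in its class modulo $L_j$ so that, along a subsequence, $\eps_kn_k\to\bar x\in\supp\omega$.

Let $O\subset V_j$ be bounded and relatively open, with Lipschitz boundary, such that $\bar x+\bar O\subset\Omega$ and $O\supset\{s\in V_j:\bar x+s\in\supp\omega\}$. Let $T$ be an open fundamental parallelepiped of $L_j'$ in its span. We normalize the measure $\mathrm ds$ on $V_j$ so that $L_j$ has covolume $1$; on a zero-dimensional space it is the unit mass. The maps
\[
u_k\coloneqq(\mathsf T^{\eps_k}_{C^k}w_k)(\eps_kn_k+\cdot)
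\]
are $\eps_kL_j'$-periodic, and $O+T$ consists of $(1+o(1))/\mu_{\eps_k}(C^k)$ periods. By Lemma \ref{lem:ext} they are bounded in $W^{1,p}(O+T)$. A subsequence converges weakly in $W^{1,p}$ and strongly in $L^p$ to a map $u$, and $u=u\circ\Pi_j$ by periodicity. Modulo $\eps_kL_j'$, the set $\eps_kE_j$ is a single copy of $\eps_kC_j$. Hence Lemma \ref{lem:fhom}(3) gives
\[
\int_O\fh_j(\nabla u)\de s\le\liminf_{k\to\infty}\frac1{\mu_{\eps_k}(C^k)}\int_{\Omega\cap\eps_kC^k}f_1\Big(\frac x{\eps_k},\nabla w_k\Big)\de x.
\]
Fix $i$, take $U=U_i$, and divide \eqref{eq:low1} and \eqref{eq:low2} by $\mu_{\eps_k}(C^k)$. The upper limit of the left-hand side of \eqref{eq:low1} is at most $c\int_O|u-U_i(\bar x+\cdot)|^p\de s$. The left-hand side of \eqref{eq:low2} is a Riemann sum, and its limit is at most $\int_O\fh_j(\nabla U_i(\bar x+s))\de s$. We choose $i$ so that the restriction of $U_i(\bar x+\cdot)$ to $O$ is close to $u$ in $W^{1,p}(O)$. By Lemma \ref{lem:fhom}(1), both inequalities then hold for large $k$, a contradiction.
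\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Let $\theta>0$, and take a closed ball containing the values of $\nabla U$ for all $U\in\U$. By Lemma \ref{lem:fhom}(2), continuity and compactness, there are $k\in\N$ and, for each $j$, finitely many smooth $(kL_j\oplus L_j')$-periodic maps with this property: for every $\xi$ in the ball, one of them, say $\phi_{j,\xi}$, attains \eqref{eq:fhom} up to $\theta$.

We cover $\supp\omega$ by finitely many cubes $S$ of a grid of side $\eta$, with centres $x_S$. We take $\zeta_S\in C_c^\infty(S;[0,1])$ equal to $1$ outside a boundary layer of width $\eta^2$. Writing $j$ for the type of $C$, we set
\[
\phi_\eps(x)\coloneqq\eps\sum_S\sum_C\zeta_S(x)\,\big(\varphi_C\,\phi_{j,\nabla U_C(x_S)}\big)\Big(\frac x\eps\Big).
\]
For small $\eps$, its gradient is bounded independently of $\eta$. The set $E_j$ is tiled by the $(kL_j\oplus L_j')$-translates of a bounded subset of $C_j$. Each tile lies in a single component $C$ and corresponds to $k^{\dim V_j}$ nearby points $n$ with $C_j+n=C$. On a rescaled tile contained in $\{\zeta_S=1\}$, the energy is at most
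\[
\eps^dk^{\dim V_j}\big(\fh_j(\nabla U_C(x_S))+\theta+c\eta\big).
\]
The remaining tiles that meet $\supp\omega$ contribute at most $c\eta$ in total for small $\eps$. We sum over the tiles, and we choose first $\theta$ and then $\eta$ small.
\end{proof}

\section{Asymptotics for patterns}\label{sec:patterns}

To prove that a family is scalable, it suffices to find, for each $\delta>0$, patterns with $\limsup_{\eps\to0}|\langle\Phi,a^\eps\rangle_\eps-\bt|\le\delta$. In doing so we may pass to subsequences of $\{a^k\}$.

\subsection{Sampling}
The coordinate directions are handled by random sampling, as in the theory of graph limits \cite{LS}.

\begin{proof}[Proof of Proposition \ref{prop:sample}]
For $1\le i\le d-m$ and $s\in\Z$, let $\xi_i(s)$ be uniformly distributed on $\{t\in\Z:\lfloor\eps t/\eta\rfloor=s\}$, and let all these variables be independent. Set $\xi(z)\coloneqq(\xi_i(z_i))_i$ and
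\[
a^z(n',t)\coloneqq a\big(n',\xi(z)+(t\bmod K)\big),
\]
with remainders taken in $[K]$. By \eqref{eq:normal}, these are patterns with the required invariance properties. For all but a fraction $O(1/K)$ of the $t\in[K]^{d-m}$ we have $\Phi(x,\tau_{(n',t)}a^z)=\Phi(x,\tau_{(n',\xi(z)+t)}a)$. Therefore the expectation of \eqref{eq:sample} differs from $\langle\Phi,a\rangle_\eps$ by at most $c(\varpi(\eta)+1/K+\eps K/\eta)$, where $\varpi$ is a modulus of continuity of $\Phi$ in $x$. Only $O(1/\eta)$ of the variables affect \eqref{eq:sample}, and each of them affects it by $O(\eta)$. So the variance is $O(\eta)$, and some outcome has the stated property if $\eta$ is small and $K$ is large.
\end{proof}

\begin{lemma}\label{lem:reduce}
If $(L_j)$ has the form \eqref{eq:normal} and $(L_j^\flat)$ is scalable in $\Z^m$, then $(L_j)$ is scalable.
\end{lemma}
\begin{proof}
Let $\langle\Phi,a^k\rangle_{\eps_k}\to\bt$, and apply Proposition \ref{prop:sample} to each $a^k$ with $k$ large. Only the indices $z$ in a fixed box $Z\subset\Z^{d-m}$ matter in \eqref{eq:sample}. Let $\hat A_j$ be the finite set of arrays $Z\times[K]^{d-m}\to A_j$ that do not depend on $z_i$ or $t_i$ for $i\in I_j$. Then $\hat a^k_j(n')\coloneqq(a_j^z(n',t))_{z,t}$ defines a pattern for $(L_j^\flat)$. The quantity \eqref{eq:sample} equals $\langle\hat\Phi,\hat a^k\rangle_{\eps_k}$ for an observable $\hat\Phi$ that does not depend on $k$. Along a subsequence it tends to some $\bt'$ with $|\bt'-\bt|\le\delta$. By assumption there are patterns $\hat a^\eps$ with $\langle\hat\Phi,\hat a^\eps\rangle_\eps\to\bt'$.

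Let $a^\eps_j(n',t)$ be the entry of $\hat a^\eps_j(n')$ with indices $(\lfloor\eps t/\eta\rfloor,t\bmod K)$, where the first index is truncated to $Z$ coordinate by coordinate. This is a pattern for $(L_j)$. By the continuity of $\Phi$ in $x$, we have $\langle\Phi,a^\eps\rangle_\eps-\langle\hat\Phi,\hat a^\eps\rangle_\eps\to0$.
\end{proof}

\subsection{Random mosaics}
We need a way to turn prescribed local statistics into a pattern. Let $A$ be finite and $K\ge2r$. For each $n\in\Z^m$, let $\bp(n)$ be a probability vector on the set of words $A^{[K]^m}$. Choose $u$ uniformly in $[K-r]^m$, and then choose a word $\beta$ with law $\bp(n-u)$. We denote by $\bp^*(n)$ the law of the subword $\beta(u+\cdot)|_{[r]^m}$. If $\bp(n)$ is the Dirac mass at $b(n+\cdot)|_{[K]^m}$ for a map $b\colon\Z^m\to A$, then $\bp^*(n)$ is the Dirac mass at $b(n+\cdot)|_{[r]^m}$.

\begin{lemma}\label{lem:mosaic}
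There is a random map $b\colon\Z^m\to A$ whose restrictions to the cubes $Kz+[K]^m$, $z\in\Z^m$, are independent, and which has the following property. If $n\bmod K\in[K-r]^m$, the law of $b(n+\cdot)|_{[r]^m}$ is within $c_mr/K$ of $\bp^*(n)$ in total variation.
\end{lemma}
\begin{proof}
For each cube we do the following, independently. We choose $o$ uniformly in $[K]^m$, and then independent words $\beta_v$ with laws $\bp(v)$, $v\in o+K\Z^m$. On the cube we set $b(v+u)\coloneqq\beta_v(u)$ for $u\in[K]^m$. If $n$ is as in the statement, then $n+[r]^m$ lies in one cube, and $n=v+u$ with $u$ uniform in $[K]^m$. The event $u\in[K-r]^m$ has probability at least $1-mr/K$, and conditionally on it the law is $\bp^*(n)$.
\end{proof}

\begin{lemma}\label{lem:free}
A scalable family in $\Z^m$ remains scalable when the subgroup $\{0\}$ is added to it.
\end{lemma}
\begin{proof}
We write the patterns as $(a,b)$, where $b\colon\Z^m\to A$ is unconstrained. Let $\langle\Phi,(a^k,b^k)\rangle_{\eps_k}\to\bt$. Composing $\Phi$ with a fixed shift changes $\langle\Phi,\cdot\rangle_\eps$ by $o(1)$, so we may assume that $\Phi$ depends only on the sites in $[r]^m$. For the same reason, the limit is unchanged if we replace $\Phi$ by
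\[
\bar\Phi(x,\alpha,\beta)\coloneqq\Av_{u\in[K-r]^m}\Phi(x,\tau_u\alpha,\tau_u\beta),\qquad\text{where }(\alpha,\beta)=(a,b)|_{[K]^m}.
\]
Consider the measure that gives mass $\eps_k^m$ to each point $\eps_kn$ with $\tau_n(a^k,b^k)|_{[K]^m}=(\alpha,\beta)$. Along a subsequence it converges weakly$^*$ to $\pi_{\alpha\beta}(x)\de x$, where $\sum\pi_{\alpha\beta}=1$, and $\bt=\int\sum\pi_{\alpha\beta}\bar\Phi(x,\alpha,\beta)\de x$. By mollifying the conditional probabilities we find probability vectors $\bq(x,\alpha)$, continuous in $x$, for which $\pi_{\alpha\beta}-\bq_\beta(\cdot,\alpha)\sum_{\beta'}\pi_{\alpha\beta'}$ is as small as we please in $L^1_{\rm loc}$. Then
\[
\Psi(x,a)\coloneqq\sum_\beta\bq_\beta(x,\alpha)\bar\Phi(x,\alpha,\beta),\qquad\alpha=a|_{[K]^m},
\]
is an observable for the original family, and $\langle\Psi,a^k\rangle_{\eps_k}$ tends to some $\bt'$ with $|\bt'-\bt|\le\delta$. Choose $a^\eps$ with $\langle\Psi,a^\eps\rangle_\eps\to\bt'$. Let $b$ be given by Lemma \ref{lem:mosaic} for $\bp(n)\coloneqq\bq(\eps n,\tau_na^\eps|_{[K]^m})$. By the definition of $\bp^*$,
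\[
\Av\langle\Phi,(a^\eps,b)\rangle_\eps=\langle\Psi,a^\eps\rangle_\eps+O(r/K)+o(1),
\]
and the variance is $O((\eps K)^m)$. We conclude by taking $K$ large.
\end{proof}

\subsection{Change of scale for nilsequences}
Regularity lemmas were used by {\sc E. Croot} \cite{Cr} and by {\sc P. Candela \& O. Sisask} \cite{CS} to prove the convergence of extremal densities of linear configurations in cyclic groups. Our observables see both the nearest neighbours and the macroscopic position. Consequently, the coefficients of the nilsequences have to move with $\eps$ in a precise way, as in $e^{\mathrm i\eps n^2}$. The next proposition shows that they can.

\begin{proposition}\label{prop:nil}
Let $G/\Gamma$ be a nilmanifold, let $\ell_1,\dots,\ell_\nu\colon\Z^m\to\Z$ be arbitrary affine forms, and let $\Psi$ be a continuous, compactly supported, vector-valued function on $\R^m\times(G/\Gamma)^\nu$. For a polynomial map $P\colon\R\to G$, set
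\[
\vec P(n)\coloneqq\big(P(\ell_i(n))\big)_{i\le\nu}\in G^\nu,\qquad\mathsf N_\eps(P)\coloneqq\eps^m\sum_{n\in\Z^m}\Psi\big(\eps n,\vec P(n)\Gamma^\nu\big).
\]
If $\eps_k\to0$, $\{P_k\}$ is bounded and $\mathsf N_{\eps_k}(P_k)\to\bt$, then there are polynomial maps $P_\eps$ with $\mathsf N_\eps(P_\eps)\to\bt$ as $\eps\to0$.
\end{proposition}
\begin{proof}
{\sc Step 1: factorization.} We prove a version of the factorization theorem of \cite{GT12} in which all coefficients stay bounded. Consider identities of polynomial maps, valid along a subsequence, of the form
\begin{equation}\label{eq:factor}
\vec P_k(n)=\sigma_k(\eps_kn)\,P_k'(n)\,\gamma(n).
\end{equation}
Here $\{\sigma_k\}$ and $\{P_k'\}$ are bounded, $P_k'$ takes values in a connected rational subgroup $G'\subset G^\nu$, and $\gamma$ has rational coefficients. One such identity has $\sigma_k=\gamma=1$. We choose one for which $\dim G'$ is minimal, and we claim that
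\begin{equation}\label{eq:irr}
\|\chi\circ P_k'\|_{\eps_k}\to\infty\qquad\text{for every character $\chi$ of }G'.
\end{equation}
Otherwise, along a further subsequence, $\chi(P_k'(n))=u_k(\eps_kn)+v_k(n)$, where the real polynomials $u_k$ are bounded and $v_k$ has integer coefficients. The $v_k$ are bounded too, so we may assume that $v_k=v$. Let $X$ be a rational element of the Lie algebra of $G'$ with $\chi(\exp X)=1$. Then
\[
\exp(-u_k(\eps_kn)X)\,P_k'(n)\,\exp(-v(n)X)
\]
is bounded and takes values in $\ker\chi$. Together with $\sigma_k\exp(u_kX)$ and $\exp(vX)\gamma$, it gives an identity \eqref{eq:factor} with a smaller subgroup. This proves \eqref{eq:irr}. We may also assume that $\sigma_k\to\sigma$ coefficientwise.

{\sc Step 2: the limit depends only on $\sigma$, $G'$ and $\gamma$.} By {\bf N1}, the sequence $\gamma(n)\Gamma^\nu$ is $q\Z^m$-periodic for some $q$, and each orbit $G'\gamma(n_0)\Gamma^\nu$ is a nilmanifold for $G'$. Let $\mathfrak m_{n_0}$ be its invariant probability measure. We split the sum defining $\mathsf N_{\eps_k}(P_k)$ into residue classes modulo $q$ and into small cubes in the variable $\eps_kn$. On each cube $\sigma_k$ is almost constant. By \eqref{eq:irr} and Lemma \ref{lem:equi},
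\[
\bt=\int_{\R^m}\Av_{n_0\in[q]^m}\int\Psi\big(x,\sigma(x)z\big)\de\mathfrak m_{n_0}(z)\de x .
\]
The same computation applies to any sequences $\eps_k\to0$ and $P_k$ that satisfy \eqref{eq:factor} and \eqref{eq:irr}, with the same $G'$ and $\gamma$ and with $\sigma_k\to\sigma$.

{\sc Step 3: elimination of quantifiers.} Let $\chi_1,\chi_2,\dots$ be the characters of $G'$. Let $R$ bound the degrees and the coefficients of $P_k$, $\sigma_k$ and $P_k'$. For $i\in\N$, let $S_i$ be the set of those $\eps>0$ for which there are polynomial maps $P\colon\R\to G$, $\tilde\sigma\colon\R^m\to G^\nu$ and $P'\colon\R^m\to G'$, with degrees and coefficients bounded by $R$, such that
\[
\vec P(n)\equiv\tilde\sigma(\eps n)P'(n)\gamma(n),\qquad|\tilde\sigma-\sigma|\le\frac1i,\qquad\|\chi_l\circ P'\|_\eps\ge i\quad\text{for }l\le i .
\]
The first condition is a finite system of polynomial equations in $\eps$ and in the coefficients. The second is a bound on the coefficients. The third is semialgebraic as well: the coefficients of $\chi_l\circ P'$ are bounded, so their distances from $\Z$ involve only finitely many integers. By the Tarski--Seidenberg theorem \cite[Theorem 2.2.1]{BCR}, projections of semialgebraic sets are semialgebraic. Hence $S_i$ is a finite union of points and intervals. It contains $\eps_k$ for all large $k$, and so it contains an interval $(0,\bar\eps_i)$. We let $i(\eps)\to\infty$ so slowly that $\eps\in S_{i(\eps)}$, and we let $P_\eps$ be a corresponding map $P$. By Step 2, $\mathsf N_\eps(P_\eps)\to\bt$ along every sequence $\eps\to0$.
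\end{proof}

\subsection{Conclusion}
The next lemma is a weak regularity lemma in the spirit of \cite{GTreg}, with values in a simplex. We prove it by the boosting argument of \cite{TTV}.

\begin{lemma}\label{lem:reg}
Let $\Sigma$ be the simplex of probability vectors on a finite set, $s\in\N$ and $\delta>0$. There are a nilmanifold $G/\Gamma$, a constant $c$, and a bounded family of polynomial maps $\R\to G$ with the following property. For every interval $I$ and every $\bp\colon I\to\Sigma$ there are a $c$-Lipschitz map $F\colon G/\Gamma\to\Sigma$ and a map $P$ in the family such that each component of $\bp-F(P(\cdot)\Gamma)$ has $U^{s+1}(I)$-norm less than $\delta$.
\end{lemma}
\begin{proof}
Let $\bq_0\in\Sigma$ be constant. Suppose that some component $(\bp-\bq_i)_\beta$ has norm at least $\delta$. Theorem \ref{thm:GTZ} gives a sequence $\phi_i(t)=F_i(b_i^tz_i)$ with $\Av_I(\bp-\bq_i)_\beta\,\phi_i\ge c_0$. Let $\bq_{i+1}$ be the nearest point projection of $\bq_i+c_0\phi_ie_\beta$ onto $\Sigma$. Then
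\[
\Av_I|\bp-\bq_{i+1}|^2\le\Av_I|\bp-\bq_i-c_0\phi_ie_\beta|^2\le\Av_I|\bp-\bq_i|^2-c_0^2 .
\]
So the process stops after at most $2/c_0^2$ steps. The last $\bq_i$ has the form $F(b^tz)$ on a fixed power of the nilmanifold in Theorem \ref{thm:GTZ}, with a uniformly Lipschitz $F$. It remains to apply {\bf N2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scale}]
By Lemma \ref{lem:reduce} it suffices to consider the groups $L_j^\flat\subset\Z^m$. If $m=0$, there are finitely many patterns and nothing depends on $\eps$. Let $m\ge1$. Equal groups can be merged by taking products of the sets $A_j$. A label with group $\Z^m$ is a constant, which we fix by passing to a subsequence. The group $\{0\}$ is covered by Lemma \ref{lem:free}, and the empty family is scalable because Riemann sums converge. We are left with the kernels of pairwise nonproportional surjective linear forms $\ell_1,\dots,\ell_J$.

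A pattern is now a family of sequences $a_j\colon\Z\to A_j$, composed with the $\ell_j$. After translating each sequence, we may assume that $\Phi$ is a function of $x$ and of the words $\alpha_j=a_j|_{[r]}$. Let $\langle\Phi,a^k\rangle_{\eps_k}\to\bt$, and fix $\delta>0$ and a large $K$. For maps $\bp_j$ from $\Z$ to the probability vectors on $A_j^{[K]}$, define
\[
\mathsf M_\eps(\bp_1,\dots,\bp_J)\coloneqq\eps^m\sum_{n\in\Z^m}\sum_{\alpha_1,\dots,\alpha_J}\Phi(\eps n,\alpha_1,\dots,\alpha_J)\prod_{j=1}^J\bp_j^*(\ell_j(n))_{\alpha_j}.
\]
If $\bp_j^k(t)$ is the Dirac mass at $a_j^k(t+\cdot)|_{[K]}$, then $\mathsf M_{\eps_k}(\bp^k)=\langle\Phi,a^k\rangle_{\eps_k}$.

By the definition of $\bp^*$, the expression $\mathsf M_\eps$ is a finite linear combination of sums as in Lemma \ref{lem:vN}. Their forms are $\ell_j(n)-u_j$ with $u_j\in[K-r]$, and their functions are components of the $\bp_j$. We apply Lemma \ref{lem:reg} on $I_{\eps_k}$ to each $\bp_j^k$, with a sufficiently small error, and we replace the arguments of $\mathsf M_{\eps_k}$ one at a time. Taking the product of the $J$ nilmanifolds, we obtain a nilmanifold $G/\Gamma$, a bounded sequence $\{P_k\}$, and uniformly Lipschitz, simplex-valued maps $F_j^k$, such that
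\[
\big|\mathsf M_{\eps_k}\big((F_j^k(P_k(\cdot)\Gamma))_j\big)-\langle\Phi,a^k\rangle_{\eps_k}\big|\le\delta\qquad\text{for large }k.
\]
Along a subsequence, $F_j^k\to F_j$ uniformly. The function $P\mapsto\mathsf M_\eps((F_j(P(\cdot)\Gamma))_j)$ has the form $\mathsf N_\eps(P)$ of Proposition \ref{prop:nil}, with the affine forms $\ell_j-u$, $u\in[K-r]$. Along a further subsequence, $\mathsf N_{\eps_k}(P_k)\to\bt'$ with $|\bt'-\bt|\le\delta$. Hence there are polynomial maps $P_\eps$ with $\mathsf N_\eps(P_\eps)\to\bt'$ as $\eps\to0$.

Finally, let $a_1,\dots,a_J$ be independent random sequences, where $a_j$ is given by Lemma \ref{lem:mosaic} in dimension one for $\bp(t)=F_j(P_\eps(t)\Gamma)$. The forms $\ell_j$ are surjective. So the points $n$ for which some $\ell_j(n)\bmod K$ lies outside $[K-r]$ form a periodic set of density at most $Jr/K$. Therefore
\[
\Av\langle\Phi,a\rangle_\eps=\mathsf N_\eps(P_\eps)+O(r/K)+o(1),
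\]
where the constant in $O(r/K)$ depends only on $\Phi$ and $J$. There are $O(1/(\eps K))$ relevant independent blocks, and each of them affects $\langle\Phi,a\rangle_\eps$ by $O(\eps K)$. Thus the variance tends to $0$, and there are outcomes $a^\eps$ with $\limsup_{\eps\to0}|\langle\Phi,a^\eps\rangle_\eps-\bt|\le\delta+O(r/K)$. As $\delta$ and $K$ are arbitrary, the family is scalable.
\end{proof}

\section{Counterexamples}\label{sec:counter}

We use the geometry \eqref{eq:layup} and the forms
\[
\ell_1(n)=n_1,\qquad\ell_2(n)=n_2,\qquad\ell_3(n)=n_1+n_2,\qquad\ell_4(n)=n_1-n_2.
\]
They satisfy $\ell_i(v_i)=0$ for all $i$, and $\ell_1(v_i)=1$ for $i=2,3,4$.

\subsection{The densities}
We design the soft phase so that it compares, in each cell, the values of $w$ on five fibres. Let $C_5\coloneqq C_1+e_1$. We choose a small ball $B\Subset D$ and bounded Lipschitz domains $T_1,\dots,T_5$. Each $T_i$ contains $B$ and meets $C_i$. It lies at positive distance from all other components of $E$ and from its own nonzero integer translates. To obtain $T_i$, we join a fixed point of $D$ to $C_i$ by an arc that avoids the other fibres and projects injectively to $\R^3/\Z^3$, and we thicken this arc.

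We identify $\R^{12}$ with $\mathbb C^6$ and write $w=(w_0,\dots,w_5)$ and $\xi=(\xi_0,\dots,\xi_5)$ accordingly. For $\theta\in(0,1)$ and a compact set $\mathscr M\subset(\mathbb S^1)^6$, let
\begin{gather*}
f_1(y,\xi)\coloneqq\theta|\xi|^2+\sum_{i=1}^5|\xi_i|^2,\qquad f_0(y,\xi)\coloneqq\theta|\xi|^2+\sum_{i=1}^5\chi_{T_i+\Z^3}(y)|\xi_i|^2,\\
g(y,u)\coloneqq\theta|u|^2+|u_0|^2+\chi_{E_1}(y)|u_1-u_5|^2+\chi_{B+\Z^3}(y)\dist^2(u,\mathscr M).
\end{gather*}
For a smooth map $\psi$ with values in $\mathbb S^1$, let $\Load(w)\coloneqq\int_\Omega(1-2\operatorname{Re}(\bar\psi w_0))\de x$. Adding $\Load$ turns the term $|w_0|^2$ into $|w_0-\psi|^2$, so all terms of $\F_\eps+\Load$ are nonnegative. In this section the constants $c$ do not depend on $\theta$.

Suppose that $A_1,\dots,A_4\colon\Z\to\mathbb S^1$ satisfy, uniformly in $n$,
\begin{equation}\label{eq:pass}
\dist\Big(\big(\psi(\eps n),A_1(\ell_1(n)),\dots,A_4(\ell_4(n)),A_1(n_1+1)\big),\mathscr M\Big)=O(\eps).
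\end{equation}
We set $w_0\coloneqq\psi$. On $\eps((C_i\cup T_i)+n)$ we set $w_i\coloneqq A_i(\ell_i(n))$ if $1\le i\le4$, and $w_5\coloneqq A_1(n_1+1)$ if $i=5$. We then cut $w_i$ off to zero within a small multiple of $\eps$ from these sets. For $i\ge1$, the map $w_i$ is constant on every fibre and on every $\eps(T_i+n)$, and $|\eps\nabla w_i|\le c$. Moreover, $w_1=w_5$ on $\eps E_1$. Hence \eqref{eq:pass} implies
\begin{equation}\label{eq:cheap}
\inf(\F_\eps+\Load)\le c\theta+O(\eps^2).
\end{equation}

\subsection{Quadratic phases}
For an $\mathbb S^1$-valued function $A$ on an abelian group we write $\Delta_zA\coloneqq A(\cdot+z)\bar A$.

\begin{proof}[Proof of Theorem \ref{thm:counter}(1)]
Let $\psi(x)\coloneqq e^{\mathrm ix_1}$ and
\[
\mathscr M\coloneqq\{u\in(\mathbb S^1)^6:u_1u_2u_3u_4=1,\ u_5=u_0u_1\}.
\]
The sequences $A_1(t)=A_2(t)=e^{\mathrm i\eps t^2/2}$ and $A_3(t)=A_4(t)=e^{-\mathrm i\eps t^2/4}$ satisfy \eqref{eq:pass}. By \eqref{eq:cheap} and Corollary \ref{cor:min}, $\min(\F+\Load)\le c\theta$.

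Now let $W\in\W$ have period $q$, and set $\sigma^2\coloneqq\G(W)+\Load(\bar W)$. We show that $\sigma$ is bounded from below by a positive constant independent of $W$, $q$ and $\theta$. The conclusion then follows by taking $\theta$ small. We write $F\approx F'$ when the average of $|F-F'|$ is at most $c\sigma$.

{\sc Step 1: the values on the fibres.} Let $\Z_q\coloneqq\Z/q\Z$. For $n\in\Z_q^3$, let $u_i(x,n)$ be the $i$-th component of $W_{C_i+n}(x)$. By the Poincar\'e inequality on $T_i+n$, we have $W_i\approx u_i$ on $B+n$. Also $W_0\approx\psi$ and $u_5(x,n)\approx u_1(x,n+e_1)$. Hence
\begin{equation}\label{eq:near}
\dist\big((\psi,u_1,\dots,u_4,u_1(\cdot,\cdot+e_1)),\mathscr M\big)\approx0 .
\end{equation}
For $1\le i\le4$, Jensen's inequality along the lines in $E_i$ with direction $v_i$ gives $\fh_i(\xi)\ge|\xi_iv_i|^2/c$. Thus $\partial_{v_i}u_i\approx0$. In the cylinder $\{x_1^2+x_2^2<1\}\cap\Omega$ we replace $u_i$ by its averages over the chords with direction $v_i$, and we project the result onto $\mathbb S^1$. This changes $u_i$ by at most $c\sigma$ on average. Recall also that $u_i(x,n+v_i)=u_i(x,n)$. We fix suitable values of $x_3$ and $n_3$, and we obtain measurable functions $A_i\colon(-1,1)\times\Z_q\to\mathbb S^1$ with
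\begin{gather}
\prod_{i=1}^4A_i\big(\ell_i(x),\ell_i(n)\big)\approx1\qquad\text{on }\{x_1^2+x_2^2<1\}\times\Z_q^2,\label{eq:rel}\\
A_1(t,k+1)\approx e^{\mathrm it}A_1(t,k)\qquad\text{on }(-\tfrac12,\tfrac12)\times\Z_q.\label{eq:freq}
\end{gather}

{\sc Step 2: third differences.} Let $I\coloneqq[0,\frac1{10}]$, and let $Y$ be uniformly distributed in $I\times\Z_q$. Given $z_2,z_3,z_4\in[-\frac1{10},\frac1{10}]\times\Z_q$, we apply $\Delta_{z_2v_2}\Delta_{z_3v_3}\Delta_{z_4v_4}$ to the product in \eqref{eq:rel}, for $(x_1,x_2)\in I^2$. The eight points involved stay in the unit disc. The factors $A_2$, $A_3$ and $A_4$ cancel, and we find
\begin{equation}\label{eq:third}
\Av_Y\big|\Delta_{z_2}\Delta_{z_3}\Delta_{z_4}A_1(Y)-1\big|\le c\sigma\qquad\text{for all such }z_2,z_3,z_4.
\end{equation}

{\sc Step 3: the frequency cannot drift.} For $s\in I$ and $k\in\Z_q$, let
\[
B_s(Y,k)\coloneqq\Delta_{(s,0)}\Delta_{(0,k)}A_1(Y),\qquad\beta_s(k)\coloneqq\Av_YB_s(Y,k),\qquad\nu(s)\coloneqq\Av_{k\in\Z_q}\beta_s(k).
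\]
Averaging \eqref{eq:third} over $z_4$ gives $\Av_Y|B_s(Y,k)-\beta_s(k)|\le c\sigma$. Since $B_s(Y,k+k')=B_s(Y,k)B_s(Y+(0,k),k')$, it follows that
\begin{equation}\label{eq:hom}
|\beta_s(k+k')-\beta_s(k)\beta_s(k')|\le c\sigma\qquad\text{for all }s,k,k'.
\end{equation}
Averaging over $k$ and $k'$, we get $|\nu(s)-\nu(s)^2|\le c\sigma$. The function $\nu$ is continuous, because translations are continuous in $L^1$, and $\nu(0)=1$. If $\sigma$ is small, we conclude that $|\nu(s)-1|\le c\sigma$ on the whole of $I$. We now average \eqref{eq:hom} over $k'$ with $k=1$, and we obtain $|\beta_s(1)-1|\le c\sigma$. On the other hand, \eqref{eq:freq} gives $|\beta_s(1)-e^{\mathrm is}|\le c\sigma$. For $s=\frac1{10}$ these two estimates bound $\sigma$ from below.
\end{proof}

\subsection{The torus}
The last argument is the linearity test of {\sc M. Blum, M. Luby \& R. Rubinfeld} \cite{BLR}.

\begin{proof}[Proof of Theorem \ref{thm:counter}(2)]
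Let $\psi\equiv e^{2\pi\mathrm i/\kappa}$ and
\[
\mathscr M\coloneqq\{u:u_0^\kappa=\dots=u_5^\kappa=1,\ u_1u_2u_3=1,\ u_5=u_0u_1\}.
\]
The constants may now depend on $\kappa$. If $\kappa\mid M$, the sequences $A_1(t)=A_2(t)=\psi^t$, $A_3(t)=\psi^{-t}$ and $A_4=1$ are $M$-periodic and satisfy \eqref{eq:pass}. So \eqref{eq:cheap} holds with $\eps=1/M$.

Let $\kappa\nmid M$ and $\sigma^2\coloneqq\F_{1/M}(w)+\Load(w)$. For $n\in\Z_M^3$, let $u_i(n)$ be the mean of $w_i$ over the closed fibre $\eps(C_i+n)$. These fibres have length at most $\sqrt2$, so their Poincar\'e constants are bounded. Using also the Poincar\'e inequality on the sets $\eps(T_i+n)$, we obtain \eqref{eq:near} again. We round the $u_i$ to $\kappa$-th roots of unity and fix a suitable $n_3$. This gives functions $A_i$ on $\Z_M$, with $A_i^\kappa=1$, such that
\[
A_1(n_1)A_2(n_2)A_3(n_1+n_2)\approx1,\qquad\Delta_1A_1\approx\psi .
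\]
Taking differences along $v_2$ and $v_3$, we get $\Delta_z\Delta_{z'}A_1\approx1$ for all $z,z'\in\Z_M$. If $\sigma$ is small, each function $\Delta_zA_1$ therefore takes a single value $\beta(z)$ on more than two thirds of $\Z_M$, and $\beta(1)=\psi$. The identity $\Delta_{z+z'}A_1(t)=\Delta_zA_1(t)\,\Delta_{z'}A_1(t+z)$ shows that $\beta$ is a homomorphism. Hence $\psi^M=1$, which contradicts $\kappa\nmid M$. Thus $\sigma$ is bounded from below independently of $w$, $M$ and $\theta$, and we conclude by taking $\theta$ small.
\end{proof}

\end{document}
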